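\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}
\usepackage{cleveref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\MST}{MST}
\newcommand{\E}{\mathbb{E}}
\let\epsilon\varepsilon

\title{Streaming Euclidean MST: Passes vs Approximation in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum spanning tree (MST) is one of the most basic objects in geometric optimization.
We study how to estimate its cost when the input $X\subseteq[\Delta]^d$ arrives as a stream of insertions and deletions,
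and the space budget is $\poly(d\log\Delta)$.
Within this budget, all known algorithms that make a constant number of passes have approximation ratio roughly logarithmic in $n=|X|$, or worse.
Chen, Cohen-Addad, Jayaram, Levi, and Waingarten [STOC 2023] reached a constant ratio, and even $1+\epsilon$ using several passes,
but their space is polynomial in $n$.

We show that for every $\alpha\ge2$, ratio $1+O(1/\alpha)$ is achievable with $\alpha$ passes and space $\poly(\alpha d\log\Delta)$.
In particular, two passes give an $O(1)$-approximation, and $O(1/\epsilon)$ passes give a $(1+\epsilon)$-approximation.
This tradeoff is optimal: for some absolute constant $c>0$ and every fixed $\alpha$, ratio $1+c/\alpha$ requires $\Omega(\sqrt n)$ bits.

We build on an idea that Chen, Jiang, and Krauthgamer [STOC 2023] devised for \textsc{Max-Cut}:
use a randomly-shifted quadtree only to choose samples, so that its distortion is paid for in space.
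Our main new ingredient is a search procedure whose radius adapts to the local density.
Its errors, summed over all distance scales, can be charged to the spanning tree with constant overlap.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Computing a minimum spanning tree is a classical task in network design and clustering,
and estimating its cost has long been a benchmark for sublinear algorithms.
In bounded-degree graphs with small integer weights, the cost can be $(1+\epsilon)$-approximated with a number of queries that does not depend on the size of the graph~\cite{CRT05}.
In an $n$-point metric space, $\tilde O(n)\cdot\poly(\epsilon^{-1})$ distance queries suffice~\cite{CS09}.
For a stream of points in $[\Delta]^d$, one pass and space $(\epsilon^{-1}\log\Delta)^{O(d)}$ suffice~\cite{FIS08},
which is satisfactory when $d$ is a constant.

Much less is understood about streams in high dimension.
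Indyk~\cite{Ind04} obtained ratio $O(d\log\Delta)$ in small space by embedding the points into a random tree,
and Chen, Jayaram, Levi, and Waingarten~\cite{CJLW22} improved the ratio to $\tilde O(\log n)$.
The logarithmic barrier was broken by Chen, Cohen-Addad, Jayaram, Levi, and Waingarten~\cite{CCJLW23}, at the price of polynomial space.
Using space $n^{O(\gamma)}d^{O(1)}$, they achieve ratio $\tilde O(\gamma^{-2})$ in one pass, and ratio
\begin{equation}\label{eq:prior}
  1+O\Big(\frac{\log\alpha+1}{\alpha\gamma}\Big)
\end{equation}
in $\alpha\ge2$ passes.
Even if we extrapolate~\eqref{eq:prior} to polylogarithmic space, by taking $\gamma=\log\log n/\log n$, a constant ratio needs about $\log n$ passes.
To our knowledge, it has remained open whether polylogarithmic space and \emph{any} constant number of passes can achieve \emph{any} constant ratio.

We resolve this problem, and determine the optimal ratio for every constant number of passes $\alpha\ge2$.
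We work in Indyk's model of \emph{dynamic geometric streams}~\cite{Ind04}.
The input is a set $X\subseteq[\Delta]^d$ of $n$ distinct points, described by a sequence of insertions and deletions,
and an $\alpha$-pass algorithm may read this sequence $\alpha$ times.
Its goal is to estimate
\[
  \MST(X):=\min_{T}\sum_{\{x,y\}\in T}\|x-y\|_2 ,
\]
where $T$ ranges over the spanning trees of $X$.
A value $\eta$ is a \emph{$\rho$-approximation} if $\MST(X)\le\eta\le\rho\cdot\MST(X)$.
A single point takes $d\log\Delta$ bits, so the natural target in high dimension is space $\poly(d\log\Delta)$.

\subsection{Our Results}

\paragraph{Constant Passes and Polylogarithmic Space}
Our main result removes both the factor $1/\gamma$ and the factor $\log\alpha$ from~\eqref{eq:prior},
and reduces the space from polynomial in $n$ to the target above.
It holds in every $\ell_p$ norm.

\begin{theorem}[Streaming MST in $\ell_p$ Norm]
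\label{thm:main}
For all integers $\alpha\ge2$ and $\Delta,d\ge1$ and every $p\ge1$,
there is a randomized algorithm that makes $\alpha$ passes over a dynamic stream describing $X\subseteq[\Delta]^d$,
uses $\poly(\alpha d\log\Delta)$ bits,
and with probability at least $0.9$ reports a $(1+O(1/\alpha))$-approximation to $\MST(X)$ in $\ell_p$.
The constant in $O(1/\alpha)$ is absolute.
\end{theorem}

Thus two passes give an $O(1)$-approximation, as was known for uniform facility location~\cite{CJKVY22},
and $O(1/\epsilon)$ passes give a $(1+\epsilon)$-approximation in space $\poly(\epsilon^{-1}d\log\Delta)$.
The optimal traveling salesman tour costs between $\MST(X)$ and $2\MST(X)$,
and the optimal Steiner tree costs between $\MST(X)/2$ and $\MST(X)$.
Both can therefore be $(2+\epsilon)$-approximated with the same resources.

\paragraph{Optimality}
The dependence on $\alpha$ cannot be improved, even with far more space.
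This follows by a short reduction from a graph-streaming lower bound of Assadi and N~\cite{AN21}, given in \Cref{sec:lb}.

\begin{theorem}[Lower Bound]
\label{thm:lb}
There is an absolute constant $c>0$ such that the following holds for every fixed $\alpha\ge1$.
Every $\alpha$-pass algorithm that reports a $(1+c/\alpha)$-approximation to the Euclidean MST cost with probability at least $2/3$ uses $\Omega(\sqrt n)$ bits,
even on insertion-only streams of at most $n$ points in $[5]^{d}$ with $d=O(\log n)$.
The constants in $\Omega(\cdot)$ and $O(\cdot)$ may depend on $\alpha$.
\end{theorem}

Together, the two theorems show that the best ratio achievable with $\alpha\ge2$ passes and space $\poly(d\log\Delta)$ is $1+\Theta(1/\alpha)$.
We have not optimized the hidden constant, which is large, or the degree of the polynomial.
Our algorithm does not address the case of a single pass.

\subsection{Technical Overview}

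It is well known~\cite{CRT05} that $\MST(X)=\int_0^\infty(c(t)-1)\,dt$,
where $c(t)$ is the number of connected components formed by joining every two points at distance at most $t$.
We estimate this number at geometrically spaced scales $t$.
This requires choosing points to inspect, and then learning about their components in few passes.

\paragraph{Sampling from a Quadtree}
For each scale $t$, round the points to a randomly-shifted grid whose cells have diameter about $\epsilon t$,
and let $V_t$ be the set of occupied cells.
The sum $\sum_t t|V_t|$ is essentially the cost of connecting $X$ in a quadtree, rescaled,
and it may exceed $\MST(X)$ by a factor $\Lambda=\poly(\epsilon^{-1}d\log\Delta)$.
Here we follow the streaming \textsc{Max-Cut} algorithm of Chen, Jiang, and Krauthgamer~\cite{CJK23}.
We use the quadtree as a guide for sampling, and evaluate the samples using true distances.
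The number of components is the sum, over all $v\in V_t$, of the reciprocal of the size of $v$'s component.
Hence $\poly(\Lambda)$ uniform samples from each $V_t$ are enough, and components with more than $\poly(\Lambda)$ cells can be ignored.
The distortion $\Lambda$ thus enters only the space bound.

\paragraph{Why Breadth-First Search Is Not Enough}
Given a sampled cell, each further pass can perform one round of breadth-first search (BFS).
Stopping after $r$ rounds, however, makes a long component look like many short ones.
For $n$ equally spaced points on a line, it overcounts by about $n/(rt)$ at scale $t$.
This causes an error of about $\MST(X)/r$ at each of roughly $\log n$ dyadic scales.
Discarding the unfinished searches is no better,
because in Cantor-like sets most of the cost comes from scales at which all components are long.

\paragraph{Exploring up to the Horizon}
On a line there is an easy remedy.
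A large ball around the sample contains few cells, and can be recovered entirely in one pass.
In high dimension, a thin component may be surrounded by a huge number of unrelated cells, and then this recovery fails.
We therefore try all radii $t,2t,4t,\ldots,Kt$ in parallel, where $K\approx\Lambda$,
and keep the largest ball that holds at most $M=K^3$ cells.
Its radius is, up to a factor of two, what we call the \emph{horizon} $h_t(v)$.
A pass now advances the search by about $h_t(v)/t$ steps.
We show that the resulting overcount at scale $t$ is $O(1/r)\cdot\sum_{v\in I_t}t/h_t(v)$, for some $t$-separated set $I_t$.

\paragraph{Charging the Error to the Tree}
The heart of the proof is a packing inequality (\Cref{lem:packing}) over dyadic scales,
\[
  \sum_t\ \sum_{v\in I_t} t\cdot\frac{t}{h_t(v)}\ \le\ O(1)\cdot\MST(X).
\]
Each $v\in I_t$ owns a piece of the tree of length $\Omega(t)$, and we charge this piece at rate $t/h_t(v)$.
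Fix a point $z$ on the tree, and let $\rho(z)$ be the radius of the smallest crowded ball around it,
where crowded means that doubling the ball captures more than $M$ cells.
The charges to $z$ from scales $t\lesssim\rho(z)$ form a geometric series.
The charges from larger scales could add up to a logarithm, so we do not make them.

This waives the charges on the parts of the tree that lie in tiny crowded balls.
These parts may contain almost all of the tree's \emph{length}.
However, they can be covered by balls of negligible total \emph{radius},
because every crowded ball uses up $M$ cells and $\sum_t t|V_t|\le\Lambda\cdot\MST(X)$.
A piece of the tree that travels a distance $\Omega(t)$ must therefore typically do most of its traveling outside these balls.
The crude quadtree bound is thus used a second time, and again its distortion is absorbed by the space, now through $M$.

\subsection{Related Work}

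Sampling occupied grid cells and exploring their neighborhoods goes back to Frahling, Indyk, and Sohler~\cite{FIS08},
who adapted the component-counting method of~\cite{CRT05}.
This approach was carried to high dimension and to multiple passes in~\cite{CCJLW23}, which is the work closest to ours.
That paper also shows that one pass needs $\Omega(\sqrt n)$ space to beat ratio $1.10$.
Our contribution is the analysis of a search whose radius varies from cell to cell.
The packing inequality is similar in spirit to the multiscale sums in Jones's traveling salesman theorem~\cite{Jon90},
but its proof needs only the Vitali covering argument.

The sampling method of~\cite{CJK23} has since been used to report a cut~\cite{MW25} and to handle general metrics~\cite{JPW25}.
Polynomial space lower bounds are known for approximating the diameter in one pass over a dynamic stream~\cite{KPSW25,PSW26}.
Chen, Khanna, and Tan~\cite{CKT22} study MST estimation in a different model, where the stream lists the pairwise distances.
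In the massively parallel setting, the algorithms of~\cite{JMNZ24,ABJ25,OS26} construct an approximate MST,
using machines whose memory is polynomial in $n$.

\section{Preliminaries}
\label{sec:prelim}

For a finite set $X$ in a metric space, $\MST(X)$ is defined as above using the metric $\dist$.
We write $B(v,\rho)$ for the closed ball of radius $\rho$ around $v$.
Let $c(t)$ be the number of components of the graph on $X$ that joins points at distance at most $t$.
By Kruskal's algorithm, exactly $c(t)-1$ edges of an MST are longer than $t$, and so
\begin{equation}\label{eq:integral}
  \MST(X)=\int_0^\infty(c(t)-1)\,dt .
\end{equation}
In the streaming algorithm we assume, as usual, that the distance between two stored points can be compared with a given threshold.

\begin{lemma}[Caro--Wei Bound~\cite{Car79,Wei81}]
\label{lem:carowei}
Every finite graph $H$ has an independent set of size at least $\sum_v 1/(1+\deg_H(v))$.
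\end{lemma}

We use three standard sketches.

\begin{lemma}[Sketching the Support~\cite{KNW10,JST11}]
\label{lem:sketches}
Let $y\in\{0,\ldots,N\}^N$ be presented as a stream of increments and decrements, and let $0<\xi,\delta<1$ and $M\ge1$.
Each of the following tasks can be performed in one pass, using $\poly(M\xi^{-1}\log(N/\delta))$ bits.
\begin{enumerate}
\item ($\ell_0$-estimation) With probability $1-\delta$, estimate the size of the support of $y$ within factor $1\pm\xi$.
\item ($\ell_0$-sampling) If $y\ne0$, report an index whose distribution is within total variation distance $\delta$ of uniform on the support.
\item (Sparse recovery) With probability $1-\delta$, report the support if its size is at most $M$, and otherwise report that it is larger.
\end{enumerate}
\end{lemma}

\section{Approximating MST by Local Exploration}
\label{sec:local}

This section applies to an arbitrary metric space.
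Let $X$ be a set of $n\ge2$ points whose pairwise distances lie in $[1,D]$, and abbreviate $\MST:=\MST(X)$.
Fix $0<\epsilon\le1/8$ such that $1/\epsilon$ is an integer. Define the set of \emph{scales}
\[
  S:=\{2^{\epsilon j}:j\in\mathbb Z\}\cap[\tfrac12,2D],\qquad L:=|S| .
\]
Let $\beta_t:=(2^\epsilon-1)t$ be the gap between $t$ and the next scale, and note that $\beta_t\le\epsilon t$.

\begin{definition}[Rounding]
\label{def:rounding}
A \emph{$\Lambda$-rounding} of $X$ consists of maps $\pi_t$, for $t\in S$, from $X$ into the metric space.
Writing $V_t:=\pi_t(X)$, we require that $\dist(x,\pi_t(x))\le\epsilon t$ for all $x$ and $t$, and that
\begin{equation}\label{eq:budget}
  \sum_{t\in S:\ |V_t|\ge2}t\,|V_t|\ \le\ \Lambda\cdot\MST .
\end{equation}
\end{definition}

Fix a $\Lambda$-rounding.
Let $G_t$ be the graph on $V_t$ that joins vertices at distance at most $t$, and let $k_t$ be its number of components.
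Let $K$ be the least power of two that is at least $\max\{\Lambda,10L\}$, and let $M:=K^3$.

\paragraph{The Estimator}
\Cref{alg:explore} explores the component of a vertex $v$ in $G_t$ for $r\ge1$ rounds.
Denote its output by $f_t(v)\in[0,1]$, and let $F_t:=\sum_{v\in V_t}f_t(v)$.
The set $R$ only grows during the execution, and it always lies inside the component of $v$.

\begin{algorithm}[ht]
\caption{Exploring from $v\in V_t$ for $r$ rounds (offline)}
\label{alg:explore}
\begin{algorithmic}[1]
\State let $R\gets\{v\}$
\For{$i=1,\ldots,r$}
  \State if $|B(u,t)\cap V_t|>M$ for some $u\in R$, then \Return $0$ \label{line:blocked}
  \For{$u\in R$}
    \State let $\rho$ be the largest radius in $\{t,2t,4t,\ldots,Kt\}$ with $|B(u,\rho)\cap V_t|\le M$
    \State let $W(u)\gets B(u,\rho)\cap V_t$
  \EndFor
  \State let $R$ be the component of $v$ in the subgraph of $G_t$ induced by $\bigcup_{u\in R}W(u)$
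  \State if $|R|>M$, then \Return $0$ \label{line:large}
\EndFor
\State \Return $1/|R|$
\end{algorithmic}
\end{algorithm}

The next theorem shows that $F_t$ can stand in for the number of components.
Its error bounds do not depend on $\Lambda$, $D$, or $n$.

\begin{theorem}
\label{thm:local}
There is an absolute constant $C$ such that, for every $\Lambda$-rounding and every $r\ge1$, the quantity
\[
  Z:=\frac{n-1}{2}+\sum_{t\in S}\beta_t\,(F_t-1)
\]
satisfies $(1-3\epsilon)\MST\le Z\le(1+4\epsilon+C/r)\MST$.
\end{theorem}

\subsection{Proof of \Cref{thm:local}}

We first check that exact component counts would give the right answer.
We then bound the difference between $F_t$ and $k_t$ at each scale, and finally sum over the scales.

\begin{lemma}
\label{lem:exact}
The quantity $Z_0:=\frac{n-1}{2}+\sum_{t\in S}\beta_t(k_t-1)$ satisfies $(1-2\epsilon)\MST\le Z_0\le(1+4\epsilon)\MST$.
\end{lemma}
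\begin{proof}
Two points at distance at most $(1-2\epsilon)t$ are mapped by $\pi_t$ to equal or adjacent vertices.
Conversely, two points mapped to equal or adjacent vertices are at distance at most $(1+2\epsilon)t$. Hence
\begin{equation}\label{eq:sandwich}
  c((1+2\epsilon)t)\le k_t\le c((1-2\epsilon)t).
\end{equation}
Write $t_j:=2^{\epsilon j}$ for all $j\in\mathbb Z$.
Set $k_t:=n$ for $t<1/2$ and $k_t:=1$ for $t>2D$.
Then~\eqref{eq:sandwich} holds for every $t_j$, and $Z_0=\sum_{j\in\mathbb Z}(t_{j+1}-t_j)(k_{t_j}-1)$.
Since $c$ is non-increasing, \eqref{eq:integral} gives
\[
  Z_0\ge\int_0^\infty\big(c((1+2\epsilon)t)-1\big)\,dt=\frac{\MST}{1+2\epsilon}.
\]
Similarly, using $t_{j+1}-t_j=2^\epsilon(t_j-t_{j-1})$,
\[
  Z_0\le2^\epsilon\int_0^\infty\big(c((1-2\epsilon)t)-1\big)\,dt=\frac{2^\epsilon\MST}{1-2\epsilon}.
\]
The lemma follows because $2^\epsilon\le1+\epsilon$ and $\epsilon\le1/8$.
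\end{proof}

\begin{lemma}[Undercount]
\label{lem:under}
For every $t\in S$, we have $F_t\ge k_t-|V_t|/M$. If $|V_t|=1$, then $F_t=k_t=1$.
\end{lemma}
\begin{proof}
Let $n_v$ be the size of the component of $v$, so that $k_t=\sum_v1/n_v$.
If the algorithm stops in line~\ref{line:blocked} or line~\ref{line:large}, then $n_v>M$.
Otherwise $f_t(v)\ge1/n_v$.
In both cases $f_t(v)\ge1/n_v-1/M$, and we sum over $v$.
The second statement is immediate.
\end{proof}

\paragraph{The Horizon}
To bound the overcount, we need to measure how fast the exploration moves.
For $v\in V_t$, let $a_t(v)$ be the smallest radius $a$ with $|B(v,a)\cap V_t|>M$, or $\infty$ if $|V_t|\le M$.

\begin{definition}[Horizon and Weight]
The \emph{horizon} and the \emph{weight} of $v\in V_t$ are
\[
  h_t(v):=\min\big\{Kt,\ \max\{t,\ a_t(v)/2\}\big\},\qquad w_t(v):=\frac{t}{h_t(v)}\in\Big[\frac1K,1\Big].
\]
We call $v$ \emph{crowded} at scale $t$ if $h_t(v)<Kt$.
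For $I\subseteq V_t$, let $w_t(I):=\sum_{v\in I}w_t(v)$.
\end{definition}

\begin{fact}
\label{fact:horizon}
The following hold for all $u,v\in V_t$.
\begin{enumerate}
\item[(a)] $|h_t(u)-h_t(v)|\le\dist(u,v)$. In particular, $w_t(u)\le2w_t(v)$ if $u$ and $v$ are adjacent.
\item[(b)] If $v$ is crowded, then $|B(v,2h_t(v))\cap V_t|>M$.
\item[(c)] Whenever \Cref{alg:explore} computes $W(u)$, this set contains $B(u,h_t(u))\cap V_t$.
\end{enumerate}
\end{fact}
\begin{proof}
(a) The function $a_t$ is either identically infinite or $1$-Lipschitz, by the triangle inequality.
Hence $h_t$ is $1$-Lipschitz.
For adjacent vertices, $h_t(v)\le h_t(u)+t\le2h_t(u)$.

(b) A crowded vertex has $2h_t(v)\ge a_t(v)$.

(c) The chosen radius $\rho$ is at least $t$, and it satisfies $\rho=Kt$ or $2\rho\ge a_t(u)$.
\end{proof}

\paragraph{Progress of the Exploration}
Give each edge $uv$ of $G_t$ the \emph{length}
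\[
  \len(uv):=\max\{w_t(u),w_t(v)\},
\]
and let $\delta_t$ be the resulting shortest-path distance, which is infinite between different components.
Let $H_t$ be the graph on $V_t$ in which distinct $u,v$ are adjacent if they are adjacent in $G_t$ or $\delta_t(u,v)\le r/4$.

\begin{lemma}
\label{lem:progress}
For every $v\in V_t$, we have $f_t(v)\le1/(1+\deg_{H_t}(v))$.
\end{lemma}
\begin{proof}
We may assume that $f_t(v)\ne0$, so all $r$ rounds are completed.
It suffices to show that the final set $R$ contains all neighbors of $v$ in $H_t$.
The neighbors in $G_t$ are added in the first round.

Now consider a path in $G_t$ that starts at $v$ and has length at most $r/4$.
Suppose that a vertex $y_0$ of the path is in $R$ at the start of some round, and let $y_1,y_2,\ldots$ be the subsequent vertices.
If they all lie in $B(y_0,h_t(y_0))$, then by \Cref{fact:horizon}(c) they all join $R$ in this round.
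Otherwise, let $y_q$ be the first one outside this ball.
Then $y_1,\ldots,y_{q-1}$ join $R$.
Consecutive vertices are at distance at most $t$, so $qt>h_t(y_0)\ge t$.
Thus $q\ge2$ and
\[
  q-1\ge\frac q2>\frac{h_t(y_0)}{2t}.
\]
By \Cref{fact:horizon}(a), each of $y_0,\ldots,y_{q-1}$ has horizon at most $2h_t(y_0)$, and hence weight at least $t/(2h_t(y_0))$.
The subpath $y_0,\ldots,y_{q-1}$ therefore has length more than $1/4$.
So each round either finishes the path or advances along it by more than $1/4$, and $r$ rounds finish it.
\end{proof}

\begin{lemma}[Overcount]
\label{lem:over}
For every $t\in S$, there is an independent set $I_t$ of $G_t$ with $|I_t|\ne1$ such that
\[
  F_t\le k_t+\frac{64}{r}\,w_t(I_t).
\]
\end{lemma}
\begin{proof}
By \Cref{lem:progress,lem:carowei}, the graph $H_t$ has an independent set $J$ with $|J|\ge F_t$.
Let $J'$ consist of those vertices of $J$ that share their component in $G_t$ with another vertex of $J$.
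Then $|J|\le k_t+|J'|$ and $|J'|\ne1$.

For each $v\in J'$, take a $\delta_t$-shortest path $v=v_0,v_1,\ldots$ to another vertex of $J$.
Its length exceeds $r/4$.
Let $P_v=(v_0,\ldots,v_m)$ be its longest prefix of length at most $r/16$, where possibly $m=0$.
By the maximality of $m$ and \Cref{fact:horizon}(a),
\[
  \frac r{16}<\sum_{i=0}^m\len(v_iv_{i+1})\le2\sum_{i=0}^m w_t(v_i).
\]
A shortest path has no chords.
Indeed, a chord $v_iv_j$ with $j\ge i+2$ would have length $\max\{w_t(v_i),w_t(v_j)\}$,
whereas the subpath from $v_i$ to $v_j$ has length at least $w_t(v_i)+w_t(v_j)$.
Hence the even-indexed vertices of $P_v$ form an independent set of $G_t$, and so do the odd-indexed ones.
Let $I(v)$ be the heavier of the two, so that $w_t(I(v))>r/64$.

We claim that for distinct $v,v'\in J'$, the paths $P_v$ and $P_{v'}$ are disjoint and no edge of $G_t$ joins them.
A common vertex would give $\delta_t(v,v')\le r/8$, contradicting the independence of $J$.
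Suppose next that $xy$ is an edge with $x\in P_v$ and $y\in P_{v'}$.
If both paths are single vertices, then $v$ and $v'$ are adjacent in $G_t$, again a contradiction.
Otherwise we may assume that $P_v$ has an edge.
Then $x$ is an endpoint of an edge of $P_v$, so $w_t(x)\le r/16$ and $\len(xy)\le r/8$.
This gives $\delta_t(v,v')\le r/16+r/8+r/16=r/4$, a contradiction that proves the claim.

Consequently, $I_t:=\bigcup_{v\in J'}I(v)$ is independent in $G_t$, and $w_t(I_t)\ge r|J'|/64$.
It is empty if $J'$ is empty, and otherwise it has at least two vertices.
\end{proof}

\paragraph{Summing over the Scales}
A single term $t\cdot w_t(I_t)$ can be as large as $\Omega(\MST)$.
The next lemma, proved in \Cref{sec:packing}, shows that the sum over all dyadic scales is no larger, up to a constant.

\begin{lemma}[Packing Inequality]
\label{lem:packing}
Let $S'\subseteq S$ be a set of scales whose pairwise ratios are integer powers of $2$.
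For each $t\in S'$, let $I_t$ be an independent set of $G_t$ with $|I_t|\ne1$. Then
\[
  \sum_{t\in S'}t\cdot w_t(I_t)\le330\cdot\MST .
\]
\end{lemma}

\paragraph{Concluding \Cref{thm:local}}
By \Cref{lem:under}, \eqref{eq:budget}, and $M\ge\Lambda$,
\[
  Z_0-Z\le\sum_{t:\ |V_t|\ge2}\frac{\epsilon t|V_t|}{M}\le\epsilon\cdot\MST .
\]
For the other direction, split the scales $2^{\epsilon j}$ into $1/\epsilon$ classes according to $j\bmod(1/\epsilon)$.
\Cref{lem:packing} applies to each class, so by \Cref{lem:over},
\[
  Z-Z_0\le\frac{64}{r}\sum_{t\in S}\epsilon t\cdot w_t(I_t)\le\frac{64\cdot330}{r}\cdot\MST .
\]
Combining these bounds with \Cref{lem:exact} proves the theorem. \qed

\subsection{Charging the Error to the Tree (Proof of \Cref{lem:packing})}
\label{sec:packing}

All scales in this proof range over $S'$.
A vertex that is not crowded has weight $1/K$, and a nonempty $I_t$ implies $|V_t|\ge2$.
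By~\eqref{eq:budget}, the vertices that are not crowded thus contribute at most $\Lambda\MST/K\le\MST$ to the sum.
Let $I_t^*$ be the set of crowded vertices in $I_t$. It remains to show that
\begin{equation}\label{eq:goal}
  \sum_t t\cdot w_t(I_t^*)\le329\cdot\MST .
\end{equation}

\paragraph{Drawing the Tree}
Every finite metric space embeds isometrically in a normed space.
We may therefore assume that $X$ and all the sets $V_t$ lie in one, and from now on balls are taken in this space.
Draw each edge of an MST as a straight segment.
Let $T$ be the resulting tree and let $\mu$ be its length measure, counting overlapping segments with multiplicity.
Then $\mu(T)=\MST$.

\paragraph{Small Crowded Balls}
A \emph{crowded ball} is a ball $B(u,h_s(u))$, where $u\in V_s$ is crowded at some scale $s$.
For a point $z$, let $\rho(z)$ be the smallest radius of a crowded ball that contains $z$, or $\infty$ if there is none.
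Define
\[
  Y_t:=\{z:\ \rho(z)\le t/20\},
\]
which is the union of the crowded balls of radius at most $t/20$.

\begin{lemma}
\label{lem:cover}
For every $t$, the set $Y_t$ is covered by a finite family $\mathcal B_t$ of balls,
each of radius at most $t/4$, whose radii sum to at most $5\MST/K$.
\end{lemma}
\begin{proof}
Scan the crowded balls of radius at most $t/20$ in non-increasing order of radius.
Select $B(u,h)$ if its double $B(u,2h)$ is disjoint from the doubles of all balls selected so far.
Let $\mathcal B_t$ consist of $B(u,5h)$ for every selected $B(u,h)$.
If $B(u',h')$ is not selected, then some selected $B(u,h)$ has $h\ge h'$ and $\dist(u,u')\le4h$,
and hence $B(u',h')\subseteq B(u,5h)$.
Thus $\mathcal B_t$ covers $Y_t$.

Consider the selected balls that come from one scale $s$.
Their doubles are disjoint, and by \Cref{fact:horizon}(b) each double contains more than $M$ vertices of $V_s$.
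So there are at most $|V_s|/M$ of them, and there are none if $|V_s|=1$.
Each has radius at most $Ks$.
By~\eqref{eq:budget}, the radii of all selected balls sum to at most
\[
  \frac KM\sum_{s:\ |V_s|\ge2}s|V_s|\le\frac{K\Lambda}{M}\MST\le\frac{\MST}{K}. \qedhere
\]
\end{proof}

\paragraph{The Piece Owned by a Vertex}
For $v\in I_t^*$, define
\[
  T_{t,v}:=\big(T\cap B(v,t/4)\big)\setminus Y_t ,
\]
and let $e_{t,v}$ be twice the sum of the radii of the balls in $\mathcal B_t$ that meet $B(v,t/4)$.
We claim that
\begin{equation}\label{eq:piece}
  t/8\le\mu(T_{t,v})+e_{t,v}.
\end{equation}
Since $|I_t|\ne1$, there is another vertex $v'\in I_t$, and $\dist(v,v')>t$.
Both $v$ and $v'$ are within distance $\epsilon t\le t/8$ of points of $X$.
As $T$ is connected, the $1$-Lipschitz function $g(z):=\dist(z,v)$ takes every value in $[t/8,t/4]$ on $T\cap B(v,t/4)$.
The image $g(T_{t,v})$ has measure at most $\mu(T_{t,v})$.
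Every other point of $T\cap B(v,t/4)$ lies in a ball of $\mathcal B_t$,
and $g$ maps such a ball into an interval whose length is twice the ball's radius.
This proves~\eqref{eq:piece}.

Multiplying~\eqref{eq:piece} by $w_t(v)\le1$ and summing gives
\begin{equation}\label{eq:two}
  \frac18\sum_t t\cdot w_t(I_t^*)\le\sum_t\sum_{v\in I_t^*}w_t(v)\,\mu(T_{t,v})+\sum_t\sum_{v\in I_t^*}e_{t,v}.
\end{equation}

\paragraph{Bounding the Two Sums}
For a fixed $t$, two points that lie in different balls $B(v,t/4)$, with $v\in I_t^*$, are at distance more than $t/2$.
A ball of $\mathcal B_t$ has diameter at most $t/2$, so it meets at most one of them.
By \Cref{lem:cover}, the second sum on the right of~\eqref{eq:two} is at most $L\cdot10\MST/K\le\MST$.

For the first sum, fix $z\in T$.
At each scale $t$, it belongs to $T_{t,v}$ for at most one $v$.
Suppose that it does.
Then $\dist(z,v)\le t/4\le h_t(v)$ and $v$ is crowded, so $\rho(z)\le h_t(v)$.
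Hence $w_t(v)\le t/\rho(z)$.
Moreover $z\notin Y_t$, so $t<20\rho(z)$.
The scales differ by powers of two, and therefore
\[
  \sum_{(t,v):\ z\in T_{t,v}}w_t(v)\ \le\sum_{t<20\rho(z)}\frac{t}{\rho(z)}\ \le\ 40 .
\]
Integrating over $z$ with respect to $\mu$ bounds the first sum by $40\cdot\MST$.
Now~\eqref{eq:two} gives $\sum_t t\cdot w_t(I_t^*)\le8\cdot41\cdot\MST$, which implies~\eqref{eq:goal}. \qed

\section{Streaming Implementation}
\label{sec:streaming}

We now prove \Cref{thm:main}. Let $\dist$ be the $\ell_p$ distance, and set
\[
  r:=\alpha-1,\qquad\epsilon:=\frac1{12r},\qquad D:=d\Delta .
\]
Distinct points of $[\Delta]^d$ are at distance between $1$ and $D$, and the number of scales is $L=O(\epsilon^{-1}\log(4d\Delta))$.
The algorithm counts $n$ exactly and reports $0$ if $n\le1$, so assume $n\ge2$.
It chooses a rounding before the stream starts, draws samples in the first pass, and explores from them in the remaining $r$ passes.

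\subsection{Rounding and Exploring in a Stream}

\paragraph{Initialization Step: Randomly-Shifted Grids}
We use one level of a randomly-shifted quadtree~\cite{Ind04} for each scale; the levels need not be nested.
For $t\in S$, let $\ell_t:=\lceil\epsilon t/d\rceil$, and draw $b_t$ uniformly from $\{0,\ldots,\ell_t-1\}^d$. Define
\[
  \pi_t(x):=\ell_t\Big\lfloor\frac{x+b_t}{\ell_t}\Big\rfloor-b_t ,
\]
where the floor is taken in each coordinate.
Thus $\pi_t(x)$ is a corner of the grid cell that contains $x$.
The shifts take $O(Ld\log(2\Delta))$ bits to store.

\begin{lemma}
\label{lem:init}
With probability at least $0.95$, the maps $\pi_t$ form a $\Lambda$-rounding of $X$ for $\Lambda:=40Ld^2/\epsilon$.
\end{lemma}
\begin{proof}
We always have $\dist(x,\pi_t(x))\le\|x-\pi_t(x)\|_1\le d(\ell_t-1)\le\epsilon t$.
A union bound over the coordinates gives, for all $x,y\in X$,
\[
  \Pr[\pi_t(x)\ne\pi_t(y)]\le\frac{\|x-y\|_1}{\ell_t}\le\frac{d^2\dist(x,y)}{\epsilon t}.
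\]
At least $|V_t|-1$ edges of a fixed MST have endpoints with different images.
Hence $\E[t(|V_t|-1)]\le d^2\MST/\epsilon$.
By Markov's inequality, with probability at least $0.95$,
\[
  \sum_{t\in S}t(|V_t|-1)\le20Ld^2\MST/\epsilon .
\]
This implies~\eqref{eq:budget}, because $|V_t|\le2(|V_t|-1)$ whenever $|V_t|\ge2$.
\end{proof}

The algorithm uses this value of $\Lambda$ to set $K$ and $M$, both of which are $\poly(\alpha d\log\Delta)$.
Let $y_t$ be the vector that counts, for each cell corner $v$, the points $x\in X$ with $\pi_t(x)=v$.
Its support is $V_t$.
Its dimension and its entries are at most $(2\Delta+1)^d$, and each stream update changes one entry by $\pm1$.
Thus \Cref{lem:sketches} applies to $y_t$.

\begin{lemma}[Exploration Algorithm]
\label{lem:explore}
Given the shifts, a scale $t$, a vertex $v\in V_t$, and $0<\delta<1$,
the value $f_t(v)$ can be computed with probability $1-\delta$ in $r$ passes, using $\poly(\alpha d\log(\Delta/\delta))$ bits.
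\end{lemma}
\begin{proof}
We implement each round of \Cref{alg:explore} in one pass.
At the start of the pass we know $R$, and $|R|\le M$.
For each $u\in R$ and each $\rho\in\{t,2t,\ldots,Kt\}$, we run sparse recovery with fresh random coins on the restriction of $y_t$ to $B(u,\rho)$.
An update to a point $x$ is forwarded to this sketch if and only if $\dist(\pi_t(x),u)\le\rho$.

At the end of the pass, each sketch either returns $B(u,\rho)\cap V_t$ or reports that this set has more than $M$ vertices.
This determines the outcome of line~\ref{line:blocked} and all the sets $W(u)$.
Their union has at most $M^2$ vertices, and the new set $R$ is computed from it in memory.
We use at most $rM(1+\log_2K)$ sketches in total, and set their failure probabilities so that they sum to at most $\delta$.
\end{proof}

\subsection{The Sampling Algorithm (Proof of \Cref{thm:main})}

\Cref{alg:stream} describes the complete algorithm.

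\begin{algorithm}[ht]
\caption{Estimating the MST cost in $r+1$ passes}
\label{alg:stream}
\begin{algorithmic}[1]
\State draw the shifts $b_t$, and let $m\gets\lceil\Lambda^2\ln(200L)\rceil$
\State in the first pass, count $n$, and for each $t\in S$:
\Statex \qquad compute an estimate $N_t\in(1\pm1/\Lambda)|V_t|$
\Statex \qquad draw $m$ independent uniform samples $v_{t,1},\ldots,v_{t,m}$ from $V_t$
\State in the next $r$ passes, compute all the values $f_t(v_{t,i})$ in parallel, using \Cref{lem:explore}
\State for each $t\in S$, let $\bar f_t\gets\frac1m\sum_i f_t(v_{t,i})$
\State for each $t\in S$, let $\widehat F_t\gets1$ if $N_t<1.5$, and $\widehat F_t\gets N_t\bar f_t$ otherwise
\State let $\widehat Z\gets\frac{n-1}2+\sum_{t\in S}\beta_t(\widehat F_t-1)$
\State \Return $\eta:=\widehat Z/(1-6\epsilon)$
\end{algorithmic}
\end{algorithm}

\paragraph{Passes and Space}
The first pass applies $\ell_0$-estimation and $\ell_0$-sampling to the vectors $y_t$.
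We give every estimator, sampler, and exploration the error parameter $\delta:=1/(300Lm)$.
There are at most $3Lm$ of them, so their total error probability is at most $0.01$.
The algorithm makes $r+1=\alpha$ passes.
Since $L$, $m$, and $M$ are all $\poly(\alpha d\log\Delta)$, so is the space, whether or not the initialization succeeds.

\paragraph{Accuracy}
Condition on shifts for which \Cref{lem:init} holds.
At a cost of $0.01$ in the success probability, we may assume that the samples are exactly uniform and that all the other sketches are correct.
For each $t$, the values $f_t(v_{t,i})$ are then independent, lie in $[0,1]$, and have mean $F_t/|V_t|$.
By Hoeffding's inequality and a union bound, with probability at least $0.99$,
\[
  \forall t\in S,\qquad\Big|\bar f_t-\frac{F_t}{|V_t|}\Big|\le\frac1\Lambda .
\]
Assume this event as well.
Since $\Lambda>4$, we have $N_t<1.5$ exactly when $|V_t|=1$, and in that case $\widehat F_t=F_t=1$.
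If $|V_t|\ge2$, then
\[
  |\widehat F_t-F_t|\le N_t\Big|\bar f_t-\frac{F_t}{|V_t|}\Big|+\frac{F_t}{|V_t|}\,\big|N_t-|V_t|\big|\le\frac{3|V_t|}{\Lambda}.
\]
Summing over the scales and using~\eqref{eq:budget}, the distortion $\Lambda$ cancels:
\[
  |\widehat Z-Z|\le\sum_{t:\ |V_t|\ge2}\epsilon t\cdot\frac{3|V_t|}{\Lambda}\le3\epsilon\cdot\MST .
\]
By \Cref{thm:local},
\[
  (1-6\epsilon)\MST\le\widehat Z\le(1+7\epsilon+C/r)\MST .
\]
Finally, $1/(1-6\epsilon)\le1+1/r$ by the choice of $\epsilon$, and $r\ge\alpha/2$.
Hence $\MST\le\eta\le(1+O(1/\alpha))\MST$.
The total failure probability is at most $0.05+0.01+0.01<0.1$.
This completes the proof of \Cref{thm:main}. \qed

\appendix
\section{A Lower Bound Based on Cycle Counting}
\label{sec:lb}

\begin{definition}[Noisy Gap Cycle Counting~\cite{AN21}]
Let $k\ge3$ and $n=6sk$.
The input is a stream listing the edges of an $n$-vertex graph.
The graph is promised to be a disjoint union of $4s$ paths on $k$ vertices each,
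together with either $2s$ cycles of length $k$ or $s$ cycles of length $2k$.
The goal is to decide which case holds.
\end{definition}

\begin{lemma}[\cite{AN21}]
\label{lem:ngc}
Every $\alpha$-pass algorithm that solves this problem with probability at least $2/3$ uses
$\Omega\big(\alpha^{-5}(n/k)^{1-O(\alpha/k)}\big)$ bits.
\end{lemma}

We turn edges into points by adding vectors that represent their endpoints.
This is a standard device in geometric hardness proofs; see, e.g.,~\cite{Tre00}.

\begin{proof}[Proof of \Cref{thm:lb}]
Let $k$ be a sufficiently large constant multiple of $\alpha$.
For fixed $\alpha$, \Cref{lem:ngc} then gives a lower bound of $\Omega(\sqrt n)$ bits.

Let $\gamma:=1/(1000k)$.
Small-bias spaces~\cite{NN93} provide vectors $g_u\in\{\pm1\}^d$, one for each vertex $u$,
with $d=\poly(k)\cdot\log n$ and $|\langle g_u,g_v\rangle|\le\gamma d$ for all $u\ne v$.
Each $g_u$ can be computed from $u$ in time $\poly(k\log n)$.
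When an edge $uv$ arrives, we insert the point
\[
  x_{uv}:=g_u+g_v+(3,\ldots,3)\in[5]^d .
\]
If two edges share an endpoint, the squared distance between their points is in $2d(1\pm\gamma)$.
If they are disjoint, it is in $4d(1\pm3\gamma)$.
So the points are distinct, and their distances are within a factor $1\pm3\gamma$ of $\sqrt{2d}$ and $2\sqrt d$, respectively.

In both cases the graph has $m=n-4s$ edges and no isolated vertices.
If it has $\kappa$ components, then the MST cost of the points is within a factor $1\pm3\gamma$ of
\[
  A(\kappa):=\sqrt{2d}\,(m-\kappa)+2\sqrt d\,(\kappa-1).
\]
The two cases have $\kappa=6s$ and $\kappa=5s$. We have
\[
  A(5s)\le2n\sqrt d
  \qquad\text{and}\qquad
  A(6s)-A(5s)=(2-\sqrt2)s\sqrt d\ge\frac{n\sqrt d}{12k}.
\]
The smallest possible cost in the first case thus exceeds the largest possible cost in the second by a factor of at least
\[
  \Big(1+\frac1{24k}\Big)\cdot\frac{1-3\gamma}{1+3\gamma}>1+\frac1{30k}.
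\]
Hence a $(1+\frac1{30k})$-approximation distinguishes the two cases.
The reduction preserves the number of passes and needs only $\poly(k\log n)$ additional bits.
The theorem follows with $c=\alpha/(30k)$, which is an absolute constant.
\end{proof}

\end{document}
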